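# Spectra of Sparse Gaussian Random Matrices: Analyticity and the Exact Singularity at Zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the limiting spectral density of sparse symmetric random matrices with Gaussian couplings. For a wide class of degree distributions, we prove that it is real analytic and strictly positive at every non-zero energy. We also prove that the iteration behind population dynamics computes it with an exponentially small error, uniformly as the regularizer is removed. For Poisson random graphs of mean degree $c\ne e$ we obtain the exact power law with which the density diverges at zero. At $c=4$ the exponent is $-0.631\ldots$, to be compared with Kühn's numerical fit $-0.61$.

## 1 Introduction

Sparse random matrices describe hopping in diluted media, vibrations of amorphous solids and linear dynamics on networks. Rodgers and Bray [1] showed that their spectral density is governed by a nonlinear integral equation. Kühn [2] recast this equation as a distributional fixed point problem for general degree distributions and solved it by population dynamics; see [3] for the cavity approach and [4, 5] for reviews. For Gaussian couplings on a Poisson graph with $c=4$ he fitted a divergence proportional to $|\lambda|^{-0.61}$, and he left the small-$\lambda$ asymptotics open. Singularities at zero have since been discussed for weighted Poisson graphs [6] and regular graphs [7].

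The existence of the limiting measure $\mu$ and the validity of the fixed point equations off the real axis are established [8–10]. For unit couplings, the atom at zero is known [11], as is the existence of a continuous part for $c>1$ [12]. Absolutely continuous spectrum is studied in [13, 14]. The closest result on small energies is that of Coste and Salez [15], also for unit couplings: the mass of $[-\lambda,\lambda]\setminus\{0\}$ is $o(\lambda)$ if $c<e$, and is not $o(\lambda)$ if $c>e$.

For continuously distributed couplings, Wegner-type arguments give local Lipschitz continuity of the integrated density away from zero; see the discussion in [16]. The published results on higher regularity on trees that we know of concern diagonal disorder which is close to Cauchy [17] or strong [18, 19].

In the present paper we prove two results for Gaussian couplings, neither of which is perturbative.

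1. The measure $\mu$ consists of a possible atom at zero and a density $\rho$ that is real analytic and positive on $\mathbb R\setminus\{0\}$. The fixed point iteration approximates $\rho$ with an error $O(\theta^n+\varepsilon)$, where $\theta<1$ does not depend on the regularizer $\varepsilon$ (Theorem 1).
2. For Poisson graphs with $c\neq e$, one has $\rho(\lambda)\sim C|\lambda|^{\nu-1}$ as $\lambda\to0$, with an explicit $\nu\in(0,1)$ (Theorem 2).

The first result rests on viewing the fixed point map as a holomorphic self-map of a convex set of characteristic functions, to which the argument of Earle and Hamilton [20] applies. The second comes from a construction of the solution out of fronts that connect the Karp–Sipser fixed points [21]. The equation for the exponent is a moment condition of the kind familiar from disordered chains [22].

Sec. 2 analyses the fixed point map. Sec. 3 contains the two theorems, their proofs and a comparison with [2]. Sec. 4 concludes, and two technical steps are carried out in the appendices.

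## 2 Fixed Point Analysis

### 2.1 General Formulation

Let $M_{ij}=c_{ij}K_{ij}$, where $(c_{ij})$ is the adjacency matrix of an Erdős–Rényi or configuration-model graph and the $K_{ij}=K_{ji}$ are independent standard Gaussians. Another variance only rescales $\lambda$. We assume that the limiting degree distribution, with mean $c$, satisfies

$$\sum_k k^{3/2}p_k<\infty,\qquad p_0+p_1<1. \tag{H}$$

Let $\mathsf d$ have law $(p_k)$ and let $\mathsf k$ have law $q_k=(k+1)p_{k+1}/c$. Their generating functions are $P$ and $Q$. By (H), $\mathbb E\sqrt{\mathsf k}<\infty$ and $q_0<1$.

We use the following standard facts [8–10]. The limit $\mu$ is the expected spectral measure at the root of the weighted unimodular Galton–Watson tree, and it is even. For $\operatorname{Re}\eta>0$,

$$m(\eta):=\int\frac{\mu(dx)}{\eta-ix}=\mathbb E\,\frac1{\eta+\sum_{j\le\mathsf d}\hat\omega_j},\qquad 
\hat\omega\overset{d}{=}\frac{K^2}{\eta+\sum_{j\le \mathsf k}\hat\omega_j}. \tag{1}$$

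The $\hat\omega_j$ are independent copies of $\hat\omega=K^2g$, where $g$ is the root entry of $(\eta-iM)^{-1}$ on a subtree. With $\eta=\varepsilon+i\lambda$, these are the equations of [2], and $\pi^{-1}\operatorname{Re}m(\eta)$ is the regularized density.

Let $\mathcal P$ be the set of functions $\phi(t)=\mathbb E e^{-tY}$, $t\ge0$, with $\operatorname{Re}Y\ge0$ and $\phi(\infty)=0$. It includes the initial conditions $\operatorname{Re}\hat\omega>0$ used in [2]. If $\mathcal C$ is a standard Cauchy variable, then $e^{-at}=\mathbb Ee^{-ita\mathcal C}$ for $a,t\ge0$, as in Lloyd's model [23]. We may therefore always take $Y=iy$ with $y$ real, and $y$ has no atoms.

For $\operatorname{Re}\eta\ge0$ and $\eta\neq0$, one step of the iteration is the map $T=T_\eta:\mathcal P\to\mathcal P$ given by

$$T\phi(t)=\mathbb E\,e^{-tK^2/X}=\mathbb E\,(1+2t/X)^{-1/2},\qquad X=\eta+\sum_{j\le\mathsf k}Y_j .$$

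Note that $X\ne0$ almost surely.

Let $A=1+\cos\vartheta$ with $\vartheta$ uniform on $[0,\pi]$, and put

$$W(x)=\mathbb E[xAe^{-xA}],\qquad \varpi(r)=\min(r,r^{-1/2}).$$

Then $W>0$ on $(0,\infty)$ and $\int_0^\infty W(x)\,dx/x=1$. On closed subsectors of $|\arg x|<\pi/2$ we have $|W(x)|\le C\varpi(|x|)$. The identity $\mathbb E(1+aA)^{-1}=(1+2a)^{-1/2}$ gives

$$T\phi(t)=1-\int_0^\infty W(ts)\,e^{-\eta s}Q(\phi(s))\,\frac{ds}s , \tag{2}$$

first for $\varepsilon>0$ and then for $\varepsilon=0$ by dominated convergence. This is a form of the Rodgers–Bray equation. For $\varepsilon>0$, the estimate of $m(\eta)$ obtained from $\phi$ is

$$m_\phi(\eta)=\int_0^\infty e^{-\eta s}P(\phi(s))\,ds . \tag{3}$$

### 2.2 Uniform Bounds

Fix a compact interval $I\subset(0,\infty)$, and let $\lambda\in I$ and $0\le\varepsilon\le1$. Negative $\lambda$ follow by conjugation. In Secs. 2 and 3.1, constants depend only on $I$ and $(p_k)$.

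Let $S=\{|\arg t|<\pi/4\}$. Let $B$ be the Banach space of holomorphic functions on $S$ with norm $\|v\|=\sup_S|v(t)|/\varpi(|t|)$. Put $\phi_0(t)=(1+2t)^{-1/2}$ and $\mathcal X=\phi_0+B$.

**Lemma 1.** *There is $R_0$ such that $\|T^3\phi-\phi_0\|\le R_0$ for all $\phi\in\mathcal P$.*

*Proof.* For $\operatorname{Re}g\ge0$ and $t\in S$,

$$|(1+2tg)^{-1/2}|\le C\min(1,|tg|^{-1/2}),\qquad |(1+2tg)^{-1/2}-1|\le C|tg|. \tag{4}$$

In $T^2\phi$ the summands are $Y_j=K_j^2g_j$, with $g_j$ independent of $K_j$. Given $\mathsf k=k\ge1$, their sum is $RZ$, where $R=\sum K_j^2$ is $\chi^2_k$-distributed and independent of $Z$, and $\operatorname{Re}Z\ge0$.

If $\operatorname{Im}Z\ge0$, or if $k=0$, then $|X|\ge\lambda$. Otherwise, turn the contour of the $R$-integration through the angle $\theta=k^{-1/2}$. This is allowed by (4), because $\operatorname{Re}X>0$ inside the sector swept out. On the new ray the angle between $\eta$ and $RZ$ is at most $\pi-\theta$, so $|X|\ge\lambda\sin\theta$. The continued $\chi^2_k$ density has total variation $(\cos\theta)^{-k/2}\le e^{1/2}$. Hence

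$$|T^2\phi(t)-1|\le C|t|\,(1+\mathbb E\sqrt{\mathsf k}).$$

The same bound holds for $T^3\phi=T^2(T\phi)$.

Now write $T^2\phi(t)=\mathbb Ee^{-ity}$. We have $|1-(T^2\phi(t))^k|\le\min(2,Ckt)$ for $t>0$. Since $|x|^{1/2}=C\int_0^\infty(1-\cos tx)t^{-3/2}dt$, it follows that $\mathbb E|y_1+\dots+y_k|^{1/2}\le C\sqrt k$. Thus $\mathbb E|X|^{1/2}\le C$ at the third step, and (4) gives $|T^3\phi(t)|\le C|t|^{-1/2}$. ∎

Write $T^n\phi(t)=\mathbb Ee^{-ity_n}$. The real variables $y_n$ can be generated by

$$y_n=-K^2/x_n,\qquad x_n=\lambda+\varepsilon\mathcal C+\sum_{j\le\mathsf k}y_{n-1,j}.$$

Let $f_0(y)=\min(|y|^{-1/2},|y|^{-2})$.

**Lemma 2.** *There is $\delta>0$ such that, for all $\phi\in\mathcal P$, the law of $y_5$ dominates $\delta f_0(y)\,dy$.*

*Proof.* Lemma 1 and the standard inequalities for characteristic functions give $\mathbb P(|y_3|>b)\le C/b$ and $\mathbb P(|y_3|<1/b)\le Cb^{-1/2}$. So there is a fixed compact interval $J\subset(0,\infty)$ with $\mathbb P(|x_3|\in J)\ge1/2$.

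Fix $k\ge1$ with $q_k>0$. The event $\{\mathsf k=k,\ |\varepsilon\mathcal C|\le\lambda/4\}$ has probability bounded below. On it we make two observations, valid for any fixed compact interval $J\subset(0,\infty)$.

(a) Suppose that $\mathbb P(x_n\in-J)$ is bounded below. With probability bounded below, all $k$ summands are then positive and bounded, so $x_{n+1}$ lies in a fixed compact subset of $(0,\infty)$.

(b) Suppose that $\mathbb P(x_n\in J)$ is bounded below. When all $k$ denominators lie in $J$, the sum is $-RZ$, with $R\sim\chi_k^2$ independent of $Z$ and $1/Z\in J$. Its density is bounded below on $[-3\lambda/2,-\lambda/2]$. Hence the law of $x_{n+1}$ dominates a constant multiple of Lebesgue measure on $[-\lambda/4,\lambda/4]$.

One of the two observations applies to $x_3$. In either case (b) applies to $x_4$. If $f$ is the density of $K^2$, the law of $y_5$ therefore dominates a constant multiple of the density $\int_0^{\lambda/4}xf(|y|x)\,dx$. This is comparable to $f_0(y)$. ∎

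**Lemma 3.** *There is $r\in(0,1)$ such that $T^5\phi+v\in\mathcal P$ whenever $\phi\in\mathcal P$ and $\|v\|<r$.*

*Proof.* Define $a(y)=\frac1{2\pi}\int v(t)e^{ity}dt$, integrating along the ray $\arg t=\frac\pi8\operatorname{sgn}y$. Then $|a(y)|\le C\|v\|f_0(y)$. The same bound holds with $v(t)e^{-\delta t}$ in place of $v$, uniformly in $\delta>0$, and for that function the ray can be turned back to the real axis. Fourier inversion and the limit $\delta\to0$ give

$$\int a(y)e^{-ity}dy=v(t)\mathbf 1_{t>0}.$$

Consequently the real signed measure $2\operatorname{Re}a(y)\,dy$ has total mass zero and has transform $v(t)$ for $t\ge0$. By Lemma 2, adding it to the law of $y_5$ gives a probability measure if $\|v\|$ is small enough. ∎

### 2.3 Contraction

Let $\mathcal D$ be the interior, in $\mathcal X$, of $\{\phi\in\mathcal P\cap\mathcal X:\|\phi-\phi_0\|<R_0+1\}$. It is bounded and convex. Let $\mathcal D_r$ be the closed convex set of points whose open $r$-ball lies in $\mathcal D$. Lemmas 1 and 3 say that $\Phi=T^5$ maps $\mathcal P$ into $\mathcal D_r$.

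A bounded map into $\mathcal X$ is holomorphic as soon as its value at each $t>0$ is holomorphic along complex lines. Indeed, Vitali's theorem extends this property to all $t\in S$, and Cauchy's estimates are uniform in $t$. Iterating (2), with $|\phi|\le1$ at each step, therefore shows that $\Phi$ is holomorphic on $\mathcal D$.

**Proposition 4.** *The map $T_\eta$ has a unique fixed point $\phi_\eta\in\mathcal P$, including when $\varepsilon=0$. There is $\theta<1$ such that $\|T^n\phi-\phi_\eta\|\le C\theta^n$ for all $\phi\in\mathcal P$ and $n\ge5$. The derivative $D\Phi(\phi_\eta)$ has spectral radius less than one.*

*Proof.* We follow [20], keeping track of constants. Let $\Delta=\operatorname{diam}\mathcal D$. Let $|v|_\phi$ be the supremum of $|Df(\phi)v|$ over holomorphic maps $f$ from $\mathcal D$ to the unit disc. The Hahn–Banach theorem and Cauchy's estimate give

$$\|v\|/\Delta\le|v|_\phi\le\|v\|/r\qquad(\phi\in\mathcal D_r).$$

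With $\tau=r/(2\Delta)$, the map $\psi\mapsto\Phi\psi+\tau(\Phi\psi-\Phi\phi)$ sends $\mathcal D$ into itself and $\phi$ to $\Phi\phi$. Holomorphic self-maps do not increase $|\cdot|$, so

$$(1+\tau)\,|D\Phi(\phi)v|_{\Phi\phi}\le|v|_\phi .$$

Hence $\|D\Phi^n\|\le(\Delta/r)(1+\tau)^{-n}$ on the convex set $\mathcal D_r$. This gives a unique fixed point of $\Phi$, the exponential convergence and the spectral bound. Since $T$ commutes with $\Phi$, it fixes the same point. ∎

For $\varepsilon>0$, uniqueness identifies $\phi_\eta(t)$ with $\mathbb Ee^{-t\hat\omega}$ from (1). At $\varepsilon=0$ the proposition concerns this transform, and makes no claim about uniqueness of the law of $\hat\omega$ itself.

## 3 Results

### 3.1 General Degree Distributions: Analyticity

**Theorem 1.** *Assume* (H).

*(a) We have $\mu=\mu(\{0\})\delta_0+\rho(\lambda)\,d\lambda$, where $\rho$ is real analytic and strictly positive on $\mathbb R\setminus\{0\}$.*

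*(b) For each compact $I\subset\mathbb R\setminus\{0\}$ there are $C<\infty$ and $\theta<1$ such that*

$$\Big|\tfrac1\pi\operatorname{Re}m_{T^n\phi}(\varepsilon+i\lambda)-\rho(\lambda)\Big|\le C(\theta^n+\varepsilon)$$

*for all $\lambda\in I$, $0<\varepsilon\le1$, $\phi\in\mathcal P$ and $n\ge5$.*

*Proof.* Let $\phi\in\mathcal D_{r/2}$. We can add to $\phi$ a small multiple of $t(1+t)^{-3/2}$, with any phase, without leaving $\mathcal P$. Hence $|\phi(s)|\le1-\delta\varpi(s)$ for $s>0$. Cauchy's estimate gives $|\phi(se^{i\alpha})-\phi(s)|\le C|\alpha|\varpi(s)$ for $|\alpha|\le\pi/8$. So there is $\beta\in(0,\pi/8]$ such that

$$|\phi(s)|\le1\qquad\text{for }|\arg s|\le\beta,\ \ \phi\in\mathcal D_{r/2}.$$

We may therefore turn the contours in (2) and (3) to the ray $\arg s=-\beta$. On this ray $|e^{-\eta s}|\le e^{-\delta|s|}$ for all $\eta$ in a complex neighbourhood of $i\lambda$.

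The rotated formula (2) gives $|T_\eta\phi(t)-1|\le C|t|$ on $S$. Since $W(ts)\,ds/s$ has integral one along the ray, it also gives

$$|T_\eta\phi(t)|\le C|t|^{-1/2}\int_0^\infty \mathbb E\min\big(1,(1+\mathsf k)s\big)\,s^{-3/2}ds\le C|t|^{-1/2}.$$

Thus $(\eta,\phi)\mapsto T_\eta\phi\in\mathcal X$ is bounded and holomorphic in a full neighbourhood of $(i\lambda,\phi_{i\lambda})$.

By Proposition 4, $1-DT(\phi_{i\lambda})$ is invertible. The implicit function theorem yields a holomorphic family of fixed points in $\mathcal D$, for $\eta$ near $i\lambda$. By uniqueness it equals $\phi_\eta$ when $\operatorname{Re}\eta>0$. The rotated formula (3) then continues $m$ holomorphically through $i\lambda$. Stieltjes inversion shows that $\mu$ has the analytic density $\rho(\lambda)=\pi^{-1}\operatorname{Re}m(i\lambda)$ there.

For $\varepsilon>0$, the number $\pi^{-1}\operatorname{Re}m(\varepsilon+i\lambda)$ is the value at zero of the continuous density of $\lambda+\varepsilon\mathcal C+\sum_{j\le\mathsf d}y_j$. Observation (b) in Lemma 2, with $\mathsf d$ in place of $\mathsf k$, bounds it below uniformly in $\varepsilon$. Hence $\rho(\lambda)>0$.

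Finally, $|P'|\le c$ on the unit disc, so the rotated formula (3) gives $|m_{T^n\phi}(\eta)-m(\eta)|\le C\|T^n\phi-\phi_\eta\|$. Analyticity gives $|m(\varepsilon+i\lambda)-m(i\lambda)|\le C\varepsilon$. Together with Proposition 4, this proves (b). ∎

The theorem covers all Poisson graphs, regular graphs of degree at least two, and scale-free graphs with $p_k\propto k^{-\gamma}$, $\gamma>5/2$.

### 3.2 Poisson Random Graphs: The Singularity at Zero

From now on $P(z)=Q(z)=e^{c(z-1)}$. Let $\gamma_*\le\gamma^*$ be the smallest and largest solutions of

$$\gamma=c\exp(-ce^{-\gamma}).$$

They satisfy $\gamma^*=ce^{-\gamma_*}$ and $\gamma_*=ce^{-\gamma^*}$. One solution is always the root $\gamma_0$ of $\gamma_0=ce^{-\gamma_0}$, and $\gamma_0<1$ exactly when $c<e$.

Any other solution belongs to a two-cycle of $\gamma\mapsto ce^{-\gamma}$. A two-cycle with difference $2\sigma>0$ must consist of the points $\sigma e^{\pm\sigma}/\sinh\sigma$, with

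$$c=\frac{\sigma}{\sinh\sigma}\,e^{\sigma\coth\sigma}. \tag{5}$$

The right side increases from $e$ to $\infty$. So there is no two-cycle for $c\le e$, and exactly one for $c>e$. It follows that

$$\xi:=\gamma_*\gamma^*=\begin{cases}\gamma_0^2,&c<e,\\ (\sigma/\sinh\sigma)^2,&c>e,\end{cases}$$

lies in $(0,1)$. Define $\kappa\in(0,\frac12)$ by $\cos\pi\kappa=\xi$.

**Theorem 2.** *Let $c\ne e$. There is $C_c\in(0,\infty)$ such that*

$$\rho(\lambda)\sim C_c\,|\lambda|^{\nu-1}\quad(\lambda\to0),\qquad \nu=\begin{cases}2\kappa,&c<e,\\ \kappa,&c>e.\end{cases}$$

The proof occupies Secs. 3.2.1–3.2.4.

#### 3.2.1 Logarithmic Variables

Put $\eta=e^{-L}$, $e_L(y)=e^{y-L}$, $w(x)=W(e^x)$ and $u_L(x)=c(1-\phi_\eta(e^x))$, where $\phi_\eta$ is the transform of $\hat\omega$ in (1). Define

$$\mathcal Wf(x)=c\int w(x+y)f(y)\,dy .$$

Equations (2) and (3) become

$$u_L=\mathcal We^{-e_L-u_L},\qquad h(L):=\eta\,m(\eta)=\int e_L\,e^{-e_L-u_L}\,dy. \tag{6}$$

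For real $L\to\infty$ we have $h(L)\to\mu(\{0\})$.

The kernel $w$ is a positive probability density. On closed substrips of $|\operatorname{Im}x|<\pi/2$, both $w$ and $w'$ are $O(\min(e^{\operatorname{Re}x},e^{-\operatorname{Re}x/2}))$. The moments of $A$ give, for $|\operatorname{Re}\theta|<\frac12$,

$$\hat w(\theta):=\int w(x)e^{\theta x}dx=\frac{2^{-\theta}\,\Gamma(1+\theta)\Gamma(\frac12-\theta)}{\sqrt\pi\,\Gamma(1-\theta)},\qquad 
\hat w(\theta)\hat w(-\theta)=\frac1{\cos\pi\theta}. \tag{7}$$

Let $\psi(x)=1-(1+2e^x)^{-1/2}$. A *profile* is a function $a+\int\psi(x+\tau)\,n(d\tau)$, where $a\ge0$ and $n$ is a positive measure with $a+n(\mathbb R)\le c$. For real $L$ the entry $g$ is positive, so $u_L(x)=c\,\mathbb E\psi(x+\log g)$ is a profile.

Profiles are nondecreasing on $\mathbb R$ and holomorphic in $|\operatorname{Im}x|<\pi$. They form a translation-invariant family that is compact for locally uniform convergence. On closed substrips they are uniformly bounded and inherit from $\psi$ the estimate

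$$|f(x)-f(\pm\infty)|\le C\,|f(\operatorname{Re}x)-f(\pm\infty)|. \tag{8}$$

We shall move contours in pairs of equations in which $\mathcal W$ expresses a bounded function on $\operatorname{Im}x=b_1$ through one on $\operatorname{Im}x=b_2$, and conversely. The right-hand sides extend both functions holomorphically and boundedly to neighbouring lines. By Cauchy's theorem, $(b_1,b_2)$ can thus be moved in small steps along any segment in the convex set

$$|b_1|<\pi/2,\qquad|b_2|<\pi,\qquad|b_1+b_2|<\pi/2. \tag{9}$$

The first two conditions keep the coefficients bounded. A single equation is the case $b_1=b_2$.

#### 3.2.2 Limiting Fronts

Choose real $L_n\to\infty$ along which $u_{L_n}(x)$, $u_{L_n}(x+L_n)$ and $u_{L_n}(x-L_n)$ converge to profiles $V$, $U_1$ and $U_2$. Passing to the limit in (6) gives

$$V=\mathcal We^{-V},\qquad U_1=\mathcal WF_2,\qquad U_2=\mathcal WF_1, \tag{10}$$

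where $F_1(y)=e^{-e^y-U_1(y)}$ and $F_2=e^{-U_2}$.

Letting $x\to\pm\infty$ in (10) shows that $U_2(-\infty)=0$ and $U_1(+\infty)=c$. It also shows that $\gamma\mapsto ce^{-\gamma}$ exchanges $V(-\infty)$ with $V(+\infty)$, and $U_1(-\infty)$ with $U_2(+\infty)$. We claim that

$$U_2(+\infty)=V(-\infty)=\gamma_*,\qquad V(+\infty)=U_1(-\infty)=\gamma^*. \tag{11}$$

For $c<e$ this is immediate, and $V\equiv\gamma_0$.

For $c>e$ we must exclude $V\equiv\gamma_0$. Let $F=e^{-e_L-u_L}$ and $p=e_L+u_L'>0$. Differentiating (6) gives $\mathcal W(Fp)=u_L'\le p$. Using $2\le p(x)/p(y)+p(y)/p(x)$, we get for any bounded interval $J$

$$c\iint_{J^2}w(x+y)F(x)F(y)\,dx\,dy\le\int_JF .$$

If $V\equiv\gamma_0$, let $L=L_n\to\infty$ and then let $J=[-b,b]$ grow. This yields $\gamma_0\le1$, which is false. So $V$ increases from $\gamma_*$ to $\gamma^*$. Monotonicity of $u_L$ gives $U_1(-\infty)\ge\gamma^*$, and (11) follows.

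**Lemma 5.** *As $x\to+\infty$, each of $U_1(-x)-\gamma^*$ and $\gamma_*-U_2(x)$ is asymptotic to a positive constant times $e^{-\kappa x}$. If $c>e$, the same holds for $V(-x)-\gamma_*$ and $\gamma^*-V(x)$.*

**Lemma 6.** *(a) Let $(G_1,G_2)$ be $(F_1,F_2)$ or $(e^{-\gamma^*},e^{-\gamma_*})$. If bounded continuous functions $z_1,z_2\ge0$ on $\mathbb R$ satisfy $z_1\le\mathcal W(G_2z_2)$ and $z_2\le\mathcal W(G_1z_1)$, then they vanish.*

*(b) The equation $v=-\mathcal W(e^{-V}v)$ has no non-zero bounded solution on $\mathbb R$.*

These lemmas are proved in Appendices A and B respectively.

#### 3.2.3 Joining the Fronts

Fix $\beta\in\{0,\pi/8\}$. In this subsection functions and integrals are taken on the line $\mathbb R+i\beta$. We let $L$ be complex, with $\ell=\operatorname{Re}L$ large and $|\operatorname{Im}L-\beta|\le7\pi/16$. Then $\operatorname{Re}e_L\ge\delta|e_L|$. Define

$$\bar u_L(x)=V(x)+[U_1(x-L)-\gamma^*]+[U_2(x+L)-\gamma_*],\qquad \bar F_L=e^{-e_L-\bar u_L}.$$

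Put $a_1(y)=e^{\gamma^*}F_1(y-L)-1$ and $a_2(y)=e^{\gamma_*}F_2(y+L)-1$, so that $\bar F_L=e^{-V}(1+a_1)(1+a_2)$. By (9), equations (10) hold on the lines involved, and they give

$$\bar u_L-\mathcal W\bar F_L=\mathcal W\big[a_1(e^{-\gamma^*}-e^{-V})+a_2(e^{-\gamma_*}-e^{-V})-e^{-V}a_1a_2\big].$$

By Lemma 5 and (8), $|a_1|\le Ce^{\kappa(\operatorname{Re}y-\ell)}$ and $|a_2|\le Ce^{-\kappa(\operatorname{Re}y+\ell)}$. The last term in the bracket is therefore $O(e^{-2\kappa\ell})$. The first two terms vanish for $c<e$ and are $O(e^{-\kappa\ell})$ for $c>e$. This is the origin of the two values of $\nu$, and we obtain

$$\|\bar u_L-\mathcal W\bar F_L\|_\infty\le Ce^{-\nu\ell}. \tag{12}$$

**Lemma 7.** *Let $\mathcal K_Lv=\mathcal W(\bar F_Lv)$. For large $\ell$, the operator $1+\mathcal K_L$ is invertible on bounded continuous functions, and its inverse is bounded uniformly in $L$.*

The proof is in Appendix B. The function $\bar u_L+v$ solves the first equation of (6) exactly when

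$$(1+\mathcal K_L)v=\mathcal W\bar F_L-\bar u_L+\mathcal W\big[\bar F_L(e^{-v}-1+v)\big].$$

By (12), Lemma 7 and the contraction principle, there is a fixed $\delta_0>0$ such that, for large $\ell$, this equation has a unique solution $v_L$ with $\|v_L\|_\infty\le\delta_0$. It is holomorphic in $L$ and satisfies

$$\|v_L\|_\infty\le Ce^{-\nu\ell}. \tag{13}$$

We check that $u_L=\bar u_L+v_L$ for all large real $L$. The functions $u_{L_n}$ are monotone, and their three local limits match by (11). Hence $u_{L_n}-\bar u_{L_n}\to0$ uniformly on $\mathbb R$. The three-lines theorem gives the same on $\mathbb R+i\beta$.

Moreover, the spectral representation of $g$ gives $|\partial_L\log g|\le1$, so $u_L$ is continuous in $L$ in the supremum norm. The set of large real $L$ with $\|u_L-\bar u_L\|_\infty<\delta_0$ is thus non-empty and open. It is also closed, by uniqueness and (13). This proves the assertion.

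Inserting $\bar u_L+v_L$ in the second equation of (6) now continues $h$ holomorphically to the whole half-strip. Let $h_\infty=\int_{\mathbb R} e^yF_1(y)\,dy$. Lemma 5 and (13) give

$$|\bar u_L(y)+v_L(y)-U_1(y-L)|\le Ce^{-\nu\ell}\big(1+e^{-\kappa(\operatorname{Re}y-\ell)}\big).$$

Integrating against $|e_Le^{-e_L}|$, we obtain

$$|h(L)-h_\infty|\le Ce^{-\nu\ell}. \tag{14}$$

In particular $h_\infty=\mu(\{0\})$.

#### 3.2.4 The Amplitude

Take $\beta=0$ and $L$ real, and set

$$Z_1^L(y)=e^{\nu L}[U_1(y)-u_L(y+L)],\qquad Z_2^L(y)=e^{\nu L}[u_L(y-L)-U_2(y)].$$

Lemma 5 and (13) give $|Z_1^L|\le C(1+e^{-\kappa y})$ and $|Z_2^L|\le C(1+e^{\kappa y})$. Subtracting (10) from (6), we have

$$Z_1^L=e^{\nu L}\,\mathcal W\big[e^{-U_2(y)}-e^{-e^{y-2L}-u_L(y-L)}\big],\qquad 
Z_2^L=e^{\nu L}\,\mathcal W\big[e^{-e^y}(e^{-u_L(y+L)}-e^{-U_1(y)})\big].$$

The term $e^{y-2L}$ changes the first integrand, including its prefactor, by at most $e^{(\nu-2\theta)L}e^{\theta y}$ for any $\theta\in(\kappa,\frac12)$. It is therefore negligible. The bound on $w'$ shows that the $Z_i^L$ are locally equicontinuous. By dominated convergence, every subsequential limit satisfies

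$$Z_1=\mathcal W(F_2Z_2),\qquad Z_2=\mathcal W(F_1Z_1).$$

By the definition of $\bar u_L$, Lemma 5 and (13), the functions $Z_1-B_1e^{-\kappa y}$ and $Z_2-B_2e^{\kappa y}$ are bounded. Here $B_1,B_2>0$ are tail constants from Lemma 5 and do not depend on the subsequence.

The difference of two limits is thus a bounded solution, and its modulus vanishes by Lemma 6(a). So the limit is unique. The negative parts of $Z_1$ and $Z_2$ are bounded subsolutions, so they vanish too. Since $Z_1\not\equiv0$,

$$e^{\nu L}(h(L)-h_\infty)\longrightarrow C_0:=\int e^yF_1(y)Z_1(y)\,dy\in(0,\infty).$$

By (14) with $\beta=\pi/8$, the left side is bounded and holomorphic on a half-strip whose interior contains the lines $\operatorname{Im}L=0$ and $\operatorname{Im}L=\pi/2$ for large $\ell$. By Vitali's theorem it also tends to $C_0$ on the second line, where $\eta=-i\lambda$ with $\lambda>0$. Hence

$$m(-i\lambda)=\frac{h_\infty}{-i\lambda}+(C_0+o(1))(-i\lambda)^{\nu-1}.$$

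Taking real parts and using the evenness of $\rho$ proves Theorem 2, with $C_c=\pi^{-1}C_0\sin(\pi\nu/2)$. ∎

### 3.3 Comparison with the Reported Spectra

Evaluating the closed formulas for the two cases treated in [2] gives the following values.

| $c$ | $\xi$ | $\kappa$ | exponent $\nu-1$ |
|---|---|---|---|
| 2 | 0.727 | 0.241 | $-0.518$ |
| 4 | 0.400 | 0.369 | $-0.631$ |

The value at $c=4$ accounts for the fitted exponent $-0.61$. At $c=2$, the small-regularizer data of [2] show an apparent gap around zero, which is filled by further regularization. Our theorems show that the total density is positive throughout that region and diverges at its centre. They also show that it is analytic at the localization transitions located in [2].

The density diverges for every $c\ne e$, in contrast with the case of unit couplings and $c<e$ [15]. Expanding $\gamma_0$ and (5) near $c=e$ gives

$$\nu\sim\frac{2\sqrt2}\pi\sqrt{1-c/e}\quad(c\uparrow e),\qquad \nu\sim\frac2\pi\sqrt{c/e-1}\quad(c\downarrow e).$$

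The singularity is therefore strongest near the Karp–Sipser threshold. The exponent is analytic through the percolation threshold $c=1$.

## 4 Conclusions

For Gaussian couplings, the fixed point equations determine an analytic, positive density at every non-zero real energy, and their iteration does not slow down as $\varepsilon\to0$. On Poisson graphs the divergence at zero is a pure power to leading order, with an explicit exponent.

Theorem 2 does not cover $c=e$, and it characterizes the amplitude without giving a closed form. Theorem 1(b) concerns the iteration of distributions, so it does not include the sampling error of a finite population. Both theorems concern the averaged density and make no statement about localization of eigenvectors. The large-$\lambda$ asymptotics are not treated here.

## Appendix A. Tails of the Fronts

We prove Lemma 5 by the Laplace transform method for travelling waves; compare [24]. Let $(f_1,f_2,\epsilon)$ be $(U_1,U_2,1)$ or, when $c>e$, $(V,V,0)$. Put $a=f_1(-\infty)$ and $b=f_2(+\infty)$, so that $ab=\xi$.

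The functions $d_1(x)=f_1(x)-a$ and $d_2(x)=b-f_2(-x)$ are positive and bounded, and they tend to zero at $-\infty$. With $\check w(x)=w(-x)$, equations (10) read

$$d_1=a\,w*(e^{d_2}-1),\qquad d_2=b\,\check w*(1-e^{-\epsilon e^y-d_1}). \tag{15}$$

The even probability density $w_2=w*\check w$ has Laplace transform $1/\cos\pi\theta$, by (7).

*Upper bound.* Let $0<\theta<\kappa$, and choose $\delta>0$ with $\xi(1+\delta)<\cos\pi\theta$. On all of $\mathbb R$,

$$e^{d_2}-1\le(1+\delta)d_2+Ce^{\theta y},\qquad 1-e^{-\epsilon e^y-d_1}\le d_1+e^{\theta y}.$$

Hence $d_1\le\xi(1+\delta)\,w_2*d_1+Ce^{\theta x}$. Iterating gives $d_1\le Ce^{\theta x}$, and then $d_2\le Ce^{\theta x}$.

*Asymptotics.* Write the two brackets in (15) as $d_2+r_2$ and $d_1+r_1$. The remainders are bounded, and by the upper bound they are $O(e^{\theta'y})$ for some $\theta'\in(\kappa,\frac12)$. With $\tilde f(\theta)=\int f(x)e^{-\theta x}dx$, we get for $0<\operatorname{Re}\theta<\kappa$

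$$\tilde d_1(\theta)=\frac{\xi\,\tilde r_1(\theta)/\cos\pi\theta+a\,\hat w(-\theta)\,\tilde r_2(\theta)}{1-\xi/\cos\pi\theta}.$$

The right side is meromorphic for $0<\operatorname{Re}\theta<\theta'$, with at most a simple pole at $\kappa$. It decays exponentially in $\operatorname{Im}\theta$, by (7) and Stirling's formula. Shifting the inversion contour gives

$$d_1(x)=A_1e^{\kappa x}+O(e^{\theta''x})\qquad\text{for some }\theta''\in(\kappa,\theta').$$

Then (15) gives $e^{-\kappa x}d_2(x)\to b\,\hat w(\kappa)A_1$ as $x\to-\infty$.

*Positivity.* Suppose that $A_1=0$. Choose $\theta\in(\kappa,\theta'')$, and $\delta>0$ such that $\varrho=\xi(1-\delta)/\cos\pi\theta>1$. On a sufficiently remote left half-line $H$ we have $1-e^{-d_1}\ge(1-\delta)d_1$. So (15) gives $d_1\ge\xi(1-\delta)\,w_2*(d_1\mathbf 1_H)$.

The integrable function $f=d_1e^{-\theta x}\mathbf 1_H$ therefore satisfies $f\ge\varrho\,w_\theta*f$ on $H$, where $w_\theta(x)=\cos(\pi\theta)\,e^{-\theta x}w_2(x)$. This is a probability density with negative mean. A random walk with these steps stays below its starting point forever with some probability $\pi_0>0$. Iterating the inequality gives $\int f\ge\varrho^n\pi_0\int f$ for every $n$, which is impossible. Hence $A_1>0$. ∎

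## Appendix B. Linear Stability

*Proof of Lemma 6.* (a) For constant coefficients we get $\|z_1\|_\infty\le\xi\|z_1\|_\infty$, which suffices.

For $(F_1,F_2)$, put $p_1=e^y+U_1'$ and $p_2=U_2'$. The functions $F_ip_i=-F_i'$ are non-negative and integrable. Differentiating (10) gives $\mathcal W(F_2p_2)=p_1-e^y$ and $\mathcal W(F_1p_1)=p_2$. Since the kernel of $\mathcal W$ is symmetric,

$$\int F_1p_1z_1\le\int F_2p_2z_2\le\int F_1(p_1-e^y)z_1 .$$

Hence $z_1=0$, and then $z_2=0$.

(b) For $c<e$, apply (a) to $|v|$. For $c>e$, we have $V'=\mathcal W(e^{-V}V')>0$. Integrating $|v|\le\mathcal W(e^{-V}|v|)$ against $e^{-V}V'$ gives the same finite number on both sides, so equality holds everywhere. Since $w>0$, the function $v$ has constant phase. The minus sign in the equation then forces $v=0$. ∎

*Proof of Lemma 7.* Fix $L$. We have $\bar F_L\to0$ at $+\infty$, and consequently $\mathcal K_Lv\to0$ at $-\infty$, uniformly for $\|v\|_\infty\le1$. The functions $\bar F_L\mathcal K_Lv$ are thus equicontinuous and uniformly small at both ends. So $\mathcal K_L^2$ is compact. By the Fredholm alternative, it suffices to prove a uniform lower bound for $1+\mathcal K_L$.

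Suppose there is none. Then there is a sequence $L^{(n)}$, with real parts $\ell_n\to\infty$, and there are $v_n$ with $\|v_n\|_\infty=1$ and $(1+\mathcal K_{L^{(n)}})v_n\to0$. Choose real $x_n$ with $|v_n(\pm x_n+i\beta)|\ge\frac12$ for one of the signs, and $x_n\ge0$.

The functions $\mathcal K_{L^{(n)}}v_n$ are uniformly Lipschitz. Along a subsequence, $v_n(\cdot\pm x_n)$ and $\bar F_{L^{(n)}}(\cdot\pm x_n)$ therefore converge locally uniformly. The limits give a non-zero bounded solution of

$$v_1=-\mathcal W(G_2v_2),\qquad v_2=-\mathcal W(G_1v_1).$$

After changing $x_n$ by a bounded amount and passing to a further subsequence, we are in one of four cases.

1. $x_n=0$. Then $v_1=v_2$ and $G_1=G_2=e^{-V}$.
2. $x_n\to\infty$ and $x_n-\ell_n\to-\infty$. Then $(G_1,G_2)=(e^{-\gamma^*},e^{-\gamma_*})$.
3. $x_n=\ell_n$ and $\operatorname{Im}L^{(n)}\to\alpha$. Then $G_1=F_1(\cdot-i\alpha)$ and $G_2=F_2(\cdot+i\alpha)$.
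4. $x_n-\ell_n\to+\infty$. Then $G_1=0$.

In case 4, $v_2=0$ and hence $v_1=0$. In cases 1–3, (9) allows us to move the two lines to where the coefficients take their real-axis values; in case 3 we move $(\beta-\alpha,\beta+\alpha)$ to $(0,0)$. Lemma 6 then shows that the solution vanishes. This is a contradiction. ∎

## References

[1] G. J. Rodgers and A. J. Bray, Phys. Rev. B **37** (1988) 3557.

[2] R. Kühn, *Spectra of sparse random matrices*, J. Phys. A **41** (2008) 295002; arXiv:0803.2886.

[3] T. Rogers, I. Pérez Castillo, R. Kühn and K. Takeda, Phys. Rev. E **78** (2008) 031116.

[4] V. A. R. Susca, P. Vivo and R. Kühn, SciPost Phys. Lect. Notes **33** (2021).

[5] O. Evnin, arXiv:2612.14776.

[6] L. F. Cugliandolo, G. Schehr, M. Tarzia and D. Venturelli, arXiv:2404.06931.

[7] E. Bogomolny and O. Giraud, arXiv:1310.1299.

[8] O. Khorunzhy, M. Shcherbina and V. Vengerovsky, J. Math. Phys. **45** (2004) 1648.

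[9] C. Bordenave and M. Lelarge, Random Struct. Algorithms **37** (2010) 332.

[10] C. Bordenave, *Spectrum of random graphs*, lecture notes (2016); *Sparse graphs and their Benjamini–Schramm limits: a spectral tour* (2025).

[11] C. Bordenave, M. Lelarge and J. Salez, Ann. Probab. **39** (2011) 1097.

[12] C. Bordenave, A. Sen and B. Virág, *Mean quantum percolation*, arXiv:1308.3755.

[13] A. Arras and C. Bordenave, Commun. Math. Phys. **403** (2023) 495.

[14] *Sharp threshold for the emergence of absolutely continuous spectrum in Galton–Watson trees*, arXiv:2612.26946.

[15] S. Coste and J. Salez, Ann. Probab. **49** (2021) 2012.

[16] V. Bapst and G. Semerjian, arXiv:1104.5637.

[17] V. Acosta and A. Klein, J. Stat. Phys. **69** (1992) 277.

[18] D. R. Dolai and M. Krishna, arXiv:2204.08660.

[19] M. Kaminaga, arXiv:2605.00478.

[20] C. J. Earle and R. S. Hamilton, Proc. Sympos. Pure Math. **16** (1970) 61.

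[21] R. M. Karp and M. Sipser, Proc. 22nd IEEE Symp. on Foundations of Computer Science (1981) 364.

[22] B. Derrida and H. J. Hilhorst, J. Phys. A **16** (1983) 2641.

[23] P. Lloyd, J. Phys. C **2** (1969) 1717.

[24] O. Diekmann and H. G. Kaper, Nonlinear Anal. **2** (1978) 721.
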